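# Large deviations of heat currents, invariance relations and the additivity principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Large Deviation Principle (LDP) is proved for the time-averaged energy current in the Kipnis–Marchioro–Presutti model with two reservoirs. At every value of the current, the deviation function is the one predicted by the additivity principle of Bodineau and Derrida, so no dynamical phase transition occurs. The result covers the chain, boxes in every dimension and, more generally, graphs on which the local voltage drops tend to zero. The geometry enters only through the effective conductance. The proof tests an invariance relation against explicit exponential functions and then identifies the large deviation limit points of an exponentially tight sequence. No trajectorial LDP is needed.

## 1. Introduction

Large fluctuations of the heat flux between two reservoirs are hard to compute from a microscopic dynamics. Bodineau and Derrida [6] proposed that, in a long diffusive chain, an atypical time-averaged current is carried by a profile that does not vary in time. Consider the heat conduction model of Kipnis, Marchioro and Presutti (KMP) [17], with reservoir temperatures $T_0$ and $T_1$. In suitable units, this *additivity principle* predicts the deviation function
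$$
I(J)=\inf_\rho\int_0^1\frac{(J+\rho'(s))^2}{4\rho(s)^2}\,ds ,\tag{1.1}
$$
where $\rho$ is positive and absolutely continuous, $\rho(0)=T_0$ and $\rho(1)=T_1$. The associated cumulant generating function is explicit, see Imparato, Lecomte and van Wijland [16] and, for the exclusion process, Derrida, Douçot and Roche [11]. Akkermans, Bodineau, Derrida and Shpielberg [1] argued that the one-dimensional answer should persist in higher dimensions, up to a geometric factor.

The principle can fail. Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim [2, 3] observed that time-dependent profiles may be cheaper, which they called a dynamical phase transition. They proved the principle for the symmetric exclusion process, whose mobility is concave. The KMP mobility is convex, and they showed, at the macroscopic level, that on a ring the transition does occur at large currents. Their survey [4, Section VI] poses as an open problem whether it occurs in the boundary driven case. Simulations by Hurtado and Garrido [14, 15] and computations by Shpielberg, Don and Akkermans [20] support the principle for the open KMP chain.

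There is a second obstacle. The energies have only exponential tails, so the standard proofs of trajectorial LDPs break down, see Bertini, Gabrielli and Lebowitz [5]. In dimensions two and higher, Heydecker [13] exhibits pathological large deviations. Carinci, Franceschini, Frassek, Giardinà and Redig [8] prove an additivity principle for an integrable relative of the model, but it concerns the stationary density rather than the current. Bodineau and Derrida [7] comment on the present lack of general rigorous derivations. To my knowledge, (1.1) has not been proved for the KMP model in any dimension.

This paper proves (1.1) for all currents and all positive temperatures. It also proves the independence of geometry, on a general class of graphs.

The strategy is borrowed from Puhalskii's treatment of many-server queues [19]. There, long-term large deviations are extracted from the invariance relation, written for test functions raised to a large power. Exponential tightness supplies large deviation (LD) limit points, and the limit of the relation identifies them. For a current, the counterpart of that relation is
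$$
\int e^{t\mathcal L}f\,d\mu=e^{t\hat\Lambda}\int f\,d\mu ,\tag{1.2}
$$
where $\mathcal L$ is a Feynman–Kac generator, $\mu$ is its principal eigenmeasure and $\hat\Lambda$ is the cumulant to be found. In [19] the passage to the limit rests on a trajectorial LDP. Here the relation is used in its infinitesimal form, which says that $\hat\Lambda$ is an average of $\mathcal Lf/f$.

Informally, in suitable dual coordinates $x$ and for $f$ of product form with exponents $\theta$, the LD limit of $\mathcal Lf/f$ is a multiple of
$$
\int\bigl(\nabla\theta\cdot\nabla x-\theta(1-\theta)|\nabla x|^2\bigr)\le\int\bigl|\nabla\arcsin\sqrt\theta\,\bigr|^2 .\tag{1.3}
$$
The bound holds for every profile $x$, which is why time dependence brings no gain. Relations (1.2) and (1.3) serve only as motivation. The proof bounds $\mathcal Lf/f$ on each finite graph.

Three issues have to be resolved.

1. The energies are unbounded. They are replaced by a weighted version of the opinion model of De Masi, Ferrari and Gabrielli [9], whose state space is compact. The coordinates in (1.3) reflect the projective symmetry of the model, for which see Tailleur, Kurchan and Lecomte [21].
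2. At the microscopic level, a product test function yields only a fraction of the negative term in (1.3). The remainder would normally come from a local equilibrium estimate. It is recovered here by perturbing the test function, in the spirit of Feng and Kurtz [12]. The perturbation winds the dual variables around a small circle and smooths the result over the graph.
3. A matching lower bound is needed. It comes from an entropy bound of Donsker–Varadhan type, with the dual process run in curved coordinates.

Section 2 specifies the model and states the main result. Section 3 introduces the dual process and states the main estimate. Sections 4 and 5 prove its two halves, and Section 6 deduces the LDP. Appendices A and B deal with electrical networks and with the variational problem (1.1), respectively.

## 2. The LDP for the time-averaged current

Fix $\alpha,T_0,T_1>0$. Consider a finite connected graph whose vertices are a set $V$ of sites and two reservoirs $\partial_0,\partial_1$. Multiple edges are allowed, loops are not, and every edge has at least one end in $V$. Site $i$ carries an energy $\zeta_i\ge0$. The edges ring at the times of independent Poisson processes of rate one. There are two kinds of edges.

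* When a *sharing edge* $ij$ rings, $(\zeta_i,\zeta_j)$ is replaced by $(B(\zeta_i+\zeta_j),(1-B)(\zeta_i+\zeta_j))$, where $B$ is a fresh Beta$(\alpha,\alpha)$ variable. If $j=\partial_k$, then $\zeta_j$ stands for a fresh Gamma variable of shape $\alpha$ and scale $T_k$, and the share of $j$ is discarded.
* A *bath edge* joins a site $i$ to a reservoir $\partial_k$. When it rings, $\zeta_i$ is replaced by a fresh Gamma variable of shape $\alpha$ and scale $T_k$.

The initial energies are independent of the clocks and of the fresh variables. The model of [17, 5] is the chain with $\alpha=1$ and a bath edge at each end. Let $Q(t)$ be the net energy passed to $\partial_1$ by time $t$, that is, the sum of the decrements of the site energies at the rings of the edges that end at $\partial_1$.

Give sharing edges conductance $c_e=1/2$ and bath edges conductance $c_e=1$. Orient the edges arbitrarily. For a function $f$ on the vertices and an edge $e=ij$, write $\nabla_e f=f_j-f_i$ and $\bar f_e=(f_i+f_j)/2$. The subscript $e$ is often omitted. Let
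$$
\mathcal E(f,g)=\sum_ec_e\nabla_e f\cdot\nabla_e g,\qquad \mathcal E(f)=\mathcal E(f,f),\qquad \Delta f(i)=\sum_{e=\{i,j\}}c_e(f_j-f_i).
$$
The inner product and the norm of $\ell^2(V)$ are denoted by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$.

The voltage $h$ is defined by $\Delta h=0$ on $V$ and $h_{\partial_k}=k$. Put
$$
\kappa=\mathcal E(h),\qquad \Gamma_i=\sum_{e\ni i}c_e(\nabla_eh)^2,\qquad \delta=\max_{i\in V}\sqrt{\Gamma_i}.
$$
Thus $\kappa>0$ is the effective conductance, and $|\nabla h|\le\sqrt2\,\delta$ on every edge. Finally, let
$$
G(\omega)=\begin{cases}\arcsin^2\sqrt\omega,&0\le\omega<1,\\ -\operatorname{arsinh}^2\sqrt{-\omega},&\omega<0,\end{cases}
$$
and
$$
\Lambda(\lambda)=G\bigl(\lambda(T_0-T_1)+\lambda^2T_0T_1\bigr),\qquad -1/T_1<\lambda<1/T_0 .
$$

Real random variables $J_n$ are said to obey the LDP for rate $v_n\to\infty$ with deviation function $I$ if $I$ has compact level sets and, for every Borel set $A$, the limit points of $v_n^{-1}\ln P(J_n\in A)$ lie between $-\inf_{\operatorname{int}A}I$ and $-\inf_{\operatorname{cl}A}I$.

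In the main result, $n$ indexes a sequence of graphs, initial conditions and times $t_n$.

**Theorem 2.1.** *Suppose that*

1. *$\delta_n\to0$,*
2. *$\kappa_nt_n/|V_n|\to\infty$,*
3. *$\sup_n|V_n|^{-1}\ln E\exp\bigl(\lambda\sum_{i\in V_n}\zeta_i(0)\bigr)<\infty$ for every $\lambda\in(0,1/T_0)$.*

*Let $v_n=\alpha\kappa_nt_n$. Then*
$$
\lim_{n\to\infty}\frac1{v_n}\ln Ee^{\lambda Q_n(t_n)}=\Lambda(\lambda),\qquad -1/T_1<\lambda<1/T_0,\tag{2.1}
$$
*and the sequence $Q_n(t_n)/v_n$ obeys the LDP in $\mathbb R$ for rate $v_n$ with the deviation function (1.1).*

**Remark 2.1.** Take the box $\{1,\dots,n\}^d$, with two opposite faces joined to the reservoirs by bath edges. Then $\kappa_n=n^{d-2}/2$ and $\delta_n=O(1/n)$. Condition 2 reads $t_n/n^2\to\infty$, so every time scale longer than the diffusive one is covered. The case $d=\alpha=1$ is the additivity conjecture for the KMP chain.

**Remark 2.2.** Condition 3 holds if the initial energies are uniformly bounded. It also holds in the steady state when the reservoirs are labelled so that $T_0\ge T_1$. Indeed, the dynamics is monotone in the reservoir variables, so the steady state is dominated by the product Gamma equilibrium at temperature $T_0$.

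## 3. A dual process with a compact state space

Fix $a,b<1$ and put
$$
m_0(y)=1-ay,\qquad m_1(y)=1-b(1-y),\qquad \omega=1-(1-a)(1-b).
$$
Define a process $Z(t)\in[0,1]^V$ and a weight $W(t)>0$ as follows. Initially $Z_i=0$ for $i\in V$, and $W=1$. By convention, $Z_{\partial_k}=k$ at all times. Suppose that an edge rings in state $z$.

* If it is a sharing edge $ij$, those of its ends that are sites take the value $\hat z=Bz_i+(1-B)z_j$. If $j=\partial_k$, then $W$ is multiplied by $m_k(\hat z)^{-\alpha}$.
* If it is a bath edge $i\partial_k$, then $W$ is multiplied by $m_k(z_i)^{-\alpha}$, and $z_i$ is reset to $k$.

**Lemma 3.1.** *Let $-1/T_1<\lambda<1/T_0$, $a=\lambda T_0$ and $b=-\lambda T_1$. With $(Z,W)$ independent of $\zeta(0)$,*
$$
Ee^{\lambda Q(t)}=E\bigl[W(t)\,e^{\lambda\langle Z(t),\zeta(0)\rangle}\bigr].
$$

*Proof.* Express the value of $Q+\langle z,\zeta\rangle$ after a ring in terms of the variables before it. For an edge between two sites, the two affected terms become $\hat z(\zeta_i+\zeta_j)$. For an edge $i\partial_k$ with fresh Gamma variable $\xi$, the quantity $Q+z_i\zeta_i$ becomes
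$$
Q+\hat z\zeta_i+(\hat z-k)\xi\quad\text{(sharing edge)},\qquad Q+k\zeta_i+(z_i-k)\xi\quad\text{(bath edge)}.
$$
Moreover, $Ee^{\lambda(y-k)\xi}=m_k(y)^{-\alpha}$ for $y\in[0,1]$.

Condition on the clocks and the Beta variables. Start from $z=0$, apply these identities from the last ring back to the first, and integrate out the Gamma variables. The result follows because the marked Poisson processes are invariant under time reversal. ∎

From now on, $C$ and $c$ denote positive constants that depend only on $a,b,\alpha$ and may change from line to line. The same applies to the constants in $O(\cdot)$. Let
$$
\epsilon=\delta+\frac{|V|}{\kappa t}.
$$
The following estimate is uniform over graphs.

**Theorem 3.1.** *Suppose that $\omega\ne0$. If $\epsilon\le c$, then*
$$
\Bigl|\frac{\ln EW(t)}{\alpha\kappa t}-G(\omega)\Bigr|\le C\epsilon^{1/5}.
$$

It follows from Theorems 4.1 and 5.1 below.

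## 4. The lower bound on the mean weight

**Theorem 4.1.** *If $\epsilon\le1$, then $\ln EW(t)\ge\alpha\kappa t\,\bigl(G(\omega)-C\epsilon^{1/4}\bigr)$.*

Let $Y$ be a copy of $Z$, and let $\gamma_e=|\nabla_eY|$. Call an edge a *boundary* edge if it ends at a reservoir, and an *interior* edge otherwise. For a process $X$, write
$$
\mathbf MX=\frac1{\kappa t}\,E\int_0^tX(s)\,ds .
$$
The next lemma controls the error terms.

**Lemma 4.1.** *Let $\epsilon\le1$. For every real function $g$ on the vertices,*
$$
\mathbf M\,\mathcal E(g,Y)=g_{\partial_1}-g_{\partial_0}+O(\epsilon\max|g|).\tag{4.1}
$$
*In particular,*
$$
\mathbf M\sum_{e\ni\partial_k}c_e\gamma_e=1+O(\epsilon),\qquad k=0,1.\tag{4.2}
$$
*In addition,*
$$
\mathbf M\sum_e\gamma_e^3\le C\epsilon^{1/2},\qquad \mathbf M\sum_{e\text{ boundary}}\gamma_e^2\le C\epsilon^{1/4}.\tag{4.3}
$$

*Proof.* The drift of $Y$ is $\Delta Y$. The function $\tilde g=g-g_{\partial_0}-(g_{\partial_1}-g_{\partial_0})h$ vanishes at the reservoirs. By (A.1),
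$$
\mathcal E(g,Y)=\kappa(g_{\partial_1}-g_{\partial_0})-\langle\tilde g,\Delta Y\rangle .
$$
The expected time integral of $\langle\tilde g,\Delta Y\rangle$ equals $E\langle\tilde g,Y(t)\rangle=O(|V|\max|g|)$. This proves (4.1). The choices $g=-\mathbf 1_{\partial_0}$ and $g=\mathbf 1_{\partial_1}$ give (4.2).

Let $u=Y-h$, which vanishes at the reservoirs. Consider a sharing edge $ij$, and put $U=Bu_i+(1-B)u_j$ and $m=\max(|u_i|,|u_j|)$. If both ends are updated, the new values of $u$ are $U+(1-B)\nabla h$ and $U-B\nabla h$. For an upper bound on the increments of $\sum u^2$ and $\sum u^4$, one may assume that both ends are updated even when one is a reservoir.

Since $E(1-2B)=0$,
$$
E[U(1-2B)]=O(|\nabla u|),\qquad E[U^3(1-2B)]=O(m^2|\nabla u|).
$$
Also,
$$
u_i^2+u_j^2-2EU^2\ge c(\nabla u)^2,\qquad u_i^4+u_j^4-2EU^4\ge c\,m^2(\nabla u)^2 .
$$
The second inequality follows by applying $y^4-U^4-4U^3(y-U)\ge\frac23y^2(y-U)^2$ to $y=u_i$ and $y=u_j$, with weights $B$ and $1-B$.

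Expand the powers, apply Young's inequality and use $m\ge|\nabla u|/2$. The edge then contributes at most
$$
-c(\nabla u)^2+C(\nabla h)^2\qquad\text{and}\qquad -c(\nabla u)^4+Cm^2(\nabla h)^2+C(\nabla h)^4
$$
to the drifts of $\sum u^2$ and $\sum u^4$, respectively. A bath edge replaces $|u_i|=|\nabla u|$ by $|\nabla h|$, so it obeys the same bounds. Both sums lie in $[0,|V|]$. Dynkin's formula therefore gives
$$
\mathbf M\sum_e\gamma_e^2\le C,\qquad \mathbf M\sum_e\gamma_e^4\le C\epsilon+C\,\mathbf M\sum_{i\in V}\Gamma_iu_i^2.\tag{4.4}
$$

Let $P_s$ be the semigroup of Appendix A and $p_s$ its kernel. Then
$$
u(s)=-P_sh+\int_0^sP_{s-s'}\,dN(s'),
$$
where $N$ is the martingale part of $Y$ and $h$ is restricted to $V$. A ring of $e$ causes a jump that is supported on $e\cap V$ and has norm at most $\gamma_e$. By the martingale isometry and the Cauchy–Schwarz inequality,
$$
Eu_i(s)^2\le(P_sh)_i^2+\int_0^s\sum_e\sum_{l\in e\cap V}p_{s-s'}(i,l)^2\,E\gamma_e(s')^2\,ds' .
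$$
Multiply by $\Gamma_i$, sum over $i$ and integrate over $s$. By (A.3), the first term contributes at most $\int_0^\infty\langle P_s\Gamma,h\rangle\,ds\le|V|$. By (A.3) and (4.4), the second contributes at most $C\delta\kappa t$. Hence $\mathbf M\sum_e\gamma_e^4\le C\epsilon$.

The Cauchy–Schwarz inequality between the second and fourth powers gives the first bound in (4.3). The same inequality between the first and third powers, together with (4.2), gives the second. ∎

*Proof of Theorem 4.1.* Let $q$ be the function of Lemma B.1. Then $\Phi(y)=\int_0^yq^{-2}$ is a smooth diffeomorphism of $[0,1]$. Choose $\Xi$ with $\Xi''=(q'/q)^2$.

The process $\Phi(Y)$ moves by the rules of Section 3, except that on a sharing edge $ij$ the mark $B$ is replaced by $\tau(B)$, where
$$
\tau(s)=\frac{\Phi(Y_j+sd)-\Phi(Y_j)}{\Phi(Y_j+d)-\Phi(Y_j)},\qquad d=Y_i-Y_j .
$$
If $d=0$, set $\tau(s)=s$. Let $\tilde W$ be the weight computed along $\Phi(Y)$. Let $H_e$ be the relative entropy of the law of $\tau(B)$ with respect to that of $B$, with $H_e=0$ on bath edges. A change of measure and Jensen's inequality give
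$$
\ln EW(t)\ge E\ln\tilde W(t)-\kappa t\,\mathbf M\sum_eH_e.\tag{4.5}
$$

Let $K=\Phi''(Y_j)/\Phi'(Y_j)$, so that $K^2=4\Xi''(Y_j)$. Uniformly in $s\in(0,1)$, and up to $O(d^2)$,
$$
\tau'(s)=1+Kd\bigl(s-\tfrac12\bigr),\qquad\frac{\tau(s)}s=1+\frac{Kd(s-1)}2,\qquad\frac{1-\tau(s)}{1-s}=1+\frac{Kds}2 .
$$
Let $R$ be the likelihood ratio of the two laws, evaluated at $\tau(B)$. It follows that
$$
\ln R=-\ln\tau'(B)-(\alpha-1)\ln\frac{\tau(B)(1-\tau(B))}{B(1-B)}=-\alpha Kd\bigl(B-\tfrac12\bigr)+O(d^2).
$$
Since $ER^{-1}=1$ and $\operatorname{Var}B=1/(4(2\alpha+1))$,
$$
H_e=E\bigl[\ln R+R^{-1}-1\bigr]=\frac{\alpha^2}{2(2\alpha+1)}\,\Xi''(Y_j)\gamma_e^2+O(\gamma_e^3).
$$
Here and in the next display, the expectation is over $B$. Taylor's formula also gives
$$
D_e:=\Xi(Y_i)+\Xi(Y_j)-2E\,\Xi(Y_j+Bd)=\frac{\alpha}{2(2\alpha+1)}\,\Xi''(Y_j)\gamma_e^2+O(\gamma_e^3).
$$
Thus $H_e=\alpha D_e+O(\gamma_e^3)$ on interior edges, and $H_e=O(\gamma_e^2)$ on boundary edges.

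Put $g=\Xi'(h)$ and consider the drift of $\sum_{i\in V}(\Xi(Y_i)-g_iY_i)$. An interior edge contributes exactly $-D_e+c_e\nabla g\,\nabla Y$. A boundary edge contributes $c_e\nabla g\,\nabla Y+O(\gamma_e^2)$, because $Y=h$ at its reservoir end. The sum itself is $O(|V|)$. By Dynkin's formula and Lemma 4.1,
$$
\mathbf M\sum_eH_e=\alpha\bigl(\Xi'(1)-\Xi'(0)\bigr)+O(\epsilon^{1/4})=\alpha\int_0^1\Bigl(\frac{q'}q\Bigr)^2+O(\epsilon^{1/4}).
$$

An edge at $\partial_0$ contributes $\alpha a\Phi'(0)c_e\gamma_e+O(\gamma_e^2)$ to the drift of $\ln\tilde W$. An edge at $\partial_1$ contributes $\alpha b\Phi'(1)c_e\gamma_e+O(\gamma_e^2)$. By (4.2), (4.3) and (B.1),
$$
\frac{E\ln\tilde W(t)}{\alpha\kappa t}=\frac{q'(0)}{q(0)}-\frac{q'(1)}{q(1)}+O(\epsilon^{1/4}).
$$
Since $(q'/q)'=-G(\omega)-(q'/q)^2$, substitution in (4.5) completes the proof. ∎

## 5. The upper bound on the mean weight

**Theorem 5.1.** *Suppose that $\omega\neq0$. If $\delta\le c$, then*
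$$
\ln EW(t)\le\alpha\kappa t\,\bigl(G(\omega)+C\delta^{1/5}\bigr)+C|V| .
$$

Let $z^e$ be the state after a ring of $e$ in state $z$, and let $W_e$ be the factor by which the ring multiplies $W$. The bounded operator
$$
\mathcal Lf(z)=\sum_e\bigl(E[W_ef(z^e)]-f(z)\bigr)
$$
generates a positive semigroup, and $E[W(t)f(Z(t))]=e^{t\mathcal L}f(0)$. The aim is to construct $F$ such that $e^{-\alpha F}\mathcal Le^{\alpha F}$ exceeds $\alpha\kappa G(\omega)$ by little, in every state. Throughout the section,
$$
\eta=\delta^{1/5},\qquad\vartheta=1-3\eta,\qquad\beta=|G(\omega)|^{1/2},
$$
and $\eta$ is assumed small.

The coordinates are introduced first. For $s\in[0,1]$, let
$$
\begin{aligned}
\theta(s)&=\tfrac12\bigl(1+\sin(\beta(2s-1))\bigr),& L&=\ln\bigl(\theta(1)/\theta(0)\bigr),&&\text{if }\omega>0,\\
\theta(s)&=\tfrac12,& L&=2\beta,&&\text{if }\omega<0 .
\end{aligned}
$$
In both cases $L>0$, and $r=\sqrt{\theta(1-\theta)}$ is smooth and concave, with $c\le r\le1/2$. When $\omega>0$, this uses $\beta<\pi/2$, and one has $\theta'=2\beta r$. The numbers
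$$
A_0=1-\theta(0)+\theta(0)e^{L},\qquad A_1=1-\theta(1)+\theta(1)e^{-L}
$$
have product $\cos^2\beta$ in the first case and $\cosh^2\beta$ in the second. Thus $A_0A_1=1-\omega$.

With $p=(1-a)/A_0$, put
$$
\ell_0(y)=1-y+py,\qquad\ell_1(y)=1-y+pe^Ly,\qquad x(y)=\ln\frac{\ell_1(y)}{\ell_0(y)} .
$$
Then $x(0)=0$, $x(1)=L$ and $c\le x'\le C$ on $[0,1]$. Direct differentiation gives
$$
\bigl(\ln\ell_0+\theta(0)x\bigr)'(0)=pA_0-1=-a,\qquad\bigl(\ln\ell_0+\theta(1)x\bigr)'(1)=1-A_1/p=b.\tag{5.1}
$$

Let $\psi(x)=\eta\,(\cos(x/\eta),\sin(x/\eta))$. For $(\theta,\xi)$ in the convex set
$$
\mathcal K=\bigl\{(\theta,\xi)\in[\theta(0),\theta(1)]\times\mathbb R^2:\ |\xi|\le\vartheta\eta\,\theta(1-\theta)\bigr\},
$$
define
$$
f_{\theta,\xi}(y)=-\ln\ell_0(y)-\theta x(y)+\xi\cdot\psi(x(y)).
$$

**Lemma 5.1.** *Let $f=f_{\theta,\xi}$ with $(\theta,\xi)\in\mathcal K$. For $y,y'\in[0,1]$ and $\hat y=By+(1-B)y'$,*
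$$
E\exp\bigl(\alpha(2f(\hat y)-f(y)-f(y'))\bigr)\le\exp\bigl(-c\eta(y-y')^2\bigr).\tag{5.2}
$$
*If, in addition, $\theta=\theta(k)$ and $\xi$ is parallel to $\psi(x(k))$, where $k\in\{0,1\}$, then*
$$
-\ln m_k(y)\le f(y)-f(k)-c\eta(y-k)^2.\tag{5.3}
$$

*Proof.* Let $w=e^{-f}$ and $g(x)=-\theta x+\xi\cdot\psi(x)$. Then $c\le w\le C$. Since $\ell_0$ and $\ell_1$ are affine,
$$
w''/w=(x')^2\,\bigl(g'^2+g'-g''\bigr).
$$
With $A=\theta(1-\theta)$, one has $|g'+\theta|\le\eta A$ and $|g''|\le\vartheta A$. Hence
$$
g'^2+g'-g''\le-A+2\eta A+\vartheta A=-\eta A ,
$$
and so $w''\le-c\eta$. Consequently,
$$
w(\hat y)\ge Bw(y)+(1-B)w(y')+c\eta B(1-B)(y-y')^2 .
$$
Inequality (5.2) now follows from the classical identity
$$
E\bigl(Bv+(1-B)v'\bigr)^{-2\alpha}=(vv')^{-\alpha},\qquad v,v'>0 .
$$
The identity is obtained by the substitution $s\mapsto sv/(sv+(1-s)v')$ in the Beta integral.

Under the additional hypothesis, $\xi\cdot\psi'(x(k))=0$. By (5.1), the tangent line to $w$ at $k$ is then $w(k)m_k(y)$. Hence $w(k)m_k(y)\ge w(y)+c\eta(y-k)^2$, which gives (5.3). ∎

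The test function is constructed next. Given a state $z$, put, at every vertex $i$,
$$
\theta_i=\theta(h_i),\quad r_i=r(h_i),\quad x_i=x(z_i),\quad\psi_i=\psi(x_i),\quad\chi_i=r_i\psi_i .
$$
Let
$$
\mathcal R(z)=\min_\sigma\bigl\{\|\chi-\sigma\|^2+\eta^{-4}\mathcal E(\sigma)\bigr\},
$$
the minimum being over $\mathbb R^2$-valued $\sigma$ that agree with $\chi$ at the reservoirs. These boundary values do not depend on $z$. Define
$$
F(z)=-\sum_{i\in V}\bigl(\ln\ell_0(z_i)+\theta_ix_i\bigr)-\frac\vartheta2\,\mathcal R(z).
$$

From now on, $\sigma$ denotes the minimiser. It satisfies $\sigma-\eta^{-4}\Delta\sigma=\chi$ on $V$. Equivalently,
$$
\mathcal E(\sigma,u)=\eta^4\langle\chi-\sigma,u\rangle\qquad\text{whenever $u$ vanishes at the reservoirs.}\tag{5.4}
$$
Since $r(\cdot)$ is concave and $h$ is harmonic, $\Delta r\le0$ on $V$. For a unit vector $\mathbf n$, the function $v=\mathbf n\cdot\sigma-\eta r$ therefore satisfies $v-\eta^{-4}\Delta v\le0$ on $V$, and $v\le0$ at the reservoirs. By the maximum principle,
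$$
|\sigma_i|\le\eta r_i.\tag{5.5}
$$
Using the minimiser for one state as a competitor for another shows that
$$
\max F-\min F\le C|V|.\tag{5.6}
$$

**Lemma 5.2.** *In every state,*
$$
e^{-\alpha F}\mathcal Le^{\alpha F}\le\alpha\bigl(\mathcal E(\theta,x)-\vartheta\,\mathcal E(r\sigma,\psi)\bigr)-c\eta\,\mathcal E(x).
$$

*Proof.* Put $\xi_i=\vartheta r_i\sigma_i$ and $f_i=f_{\theta_i,\xi_i}$. By (5.5), $(\theta_i,\xi_i)\in\mathcal K$. At the reservoirs, the additional hypothesis of Lemma 5.1 holds.

A ring of $e$ changes $\chi$ by a vector $d$ that is supported on $e\cap V$. Since the new value lies between the two old ones, $\sum_i|d_i|\le|\nabla_ex|$. The moduli $|\chi_i|=\eta r_i$ do not change. Expanding around $\sigma$ and using (5.4) gives
$$
\mathcal R(z^e)=\mathcal R(z)-2\langle d,\sigma\rangle+\min_u\bigl\{\|u\|^2+\eta^{-4}\mathcal E(u)-2\langle d,u\rangle\bigr\},
$$
where $u$ vanishes at the reservoirs. By (A.2),
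$$
\max_i|u_i|^2\le\sqrt2\,\eta^2\bigl(\|u\|^2+\eta^{-4}\mathcal E(u)\bigr).
$$
The last minimum is thus at least $-\sqrt2\,\eta^2(\nabla_ex)^2$. Hence
$$
F(z^e)-F(z)\le\sum_{i\in e\cap V}\bigl(f_i(z_i^e)-f_i(z_i)\bigr)+\eta^2(\nabla_ex)^2.\tag{5.7}
$$

Let $e=ij$ and
$$
\Psi_e=\nabla\theta\,\nabla x-\nabla\xi\cdot\nabla\psi=f_i(z_j)-f_i(z_i)+f_j(z_i)-f_j(z_j).
$$
Suppose that $e$ is a sharing edge. Use (5.7), and also (5.3) if one end is a reservoir. The quantity $\alpha^{-1}\ln W_e+F(z^e)-F(z)-\eta^2(\nabla x)^2$ is then at most
$$
f_i(\hat z)-f_i(z_i)+f_j(\hat z)-f_j(z_j)=2\bar f(\hat z)-\bar f(z_i)-\bar f(z_j)+\tfrac12\Psi_e ,
$$
where $\bar f=(f_i+f_j)/2$. Since $\mathcal K$ is convex, (5.2) applies to $\bar f$. If $e$ is a bath edge, then (5.7) and (5.3) bound the same quantity by $\Psi_e-c\eta(\nabla x)^2$. In both cases, for small $\eta$,
$$
E\bigl[W_e\,e^{\alpha(F(z^e)-F(z))}\bigr]\le\exp\bigl(\alpha c_e\Psi_e-c\eta(\nabla x)^2\bigr).
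$$

Now $|\nabla\theta|\le C\delta$, $|\nabla\xi|\le\eta$ and $|\nabla\psi|\le|\nabla x|\le L$. The exponent is therefore $O(\eta|\nabla x|)$. Apply $e^v-1\le v+v^2$, valid for $|v|\le1$, and absorb the quadratic term by decreasing $c$. Summation over the edges completes the proof. ∎

The next lemma takes the place of a local equilibrium estimate. Let $X=\mathcal E(x)$. By (A.1), $X\ge L^2\kappa$.

**Lemma 5.3.** *In every state,*
$$
\mathcal E(r\sigma,\psi)\ge\mathcal E(\theta,x)-\kappa G(\omega)-C\eta\sqrt{\kappa X}-C\eta^2X .
$$

*Proof.* The product rule $\nabla(fg)=\bar f\,\nabla g+\bar g\,\nabla f$ is used repeatedly. Since $\mathcal E(\psi)\le X$ and $\mathcal E(r)\le C\kappa$, it gives $\mathcal E(\chi)\le CX$.

Let $u=\chi-\sigma$. By (5.4), $\mathcal E(\sigma,u)=\eta^4\|u\|^2\ge0$. With the Cauchy–Schwarz inequality, this yields
$$
\mathcal E(\sigma)\le\mathcal E(\sigma,\chi)\le\mathcal E(\chi)\le CX,\qquad\|u\|\le C\eta^{-2}\sqrt X.\tag{5.8}
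$$
Next,
$$
\nabla(r\sigma)\cdot\nabla\psi-\nabla\sigma\cdot\nabla\chi=\nabla r\,\bigl(\bar\sigma\cdot\nabla\psi-\bar\psi\cdot\nabla\sigma\bigr).
$$
As $|\sigma|\le\eta$ and $|\psi|=\eta$, it follows from (5.8) that
$$
\mathcal E(r\sigma,\psi)\ge\mathcal E(\sigma)-C\eta\sqrt{\kappa X}.\tag{5.9}
$$

Introduce the unit vectors $\nu_i=\psi'(x_i)$. Expanding $|\nabla\sigma-\beta\,\nabla h\,\bar\nu|^2\ge0$ gives
$$
\mathcal E(\sigma)\ge2\beta\sum_ec_e\nabla h\;\bar\nu\cdot(\nabla\chi-\nabla u)-\beta^2\kappa.\tag{5.10}
$$

Consider the term with $\nabla u$. The function $\nu\cdot u$ vanishes at the reservoirs, so $\mathcal E(h,\nu\cdot u)=0$. Since $|\nabla\nu|\le|\nabla x|/\eta$,
$$
\Bigl|\sum_ec_e\nabla h\;\bar\nu\cdot\nabla u\Bigr|=\Bigl|\sum_ec_e\nabla h\;\bar u\cdot\nabla\nu\Bigr|\le\delta\,\|u\|\,\frac{\sqrt X}\eta\le C\eta^2X ,
$$
where the last step uses (5.8) and $\delta=\eta^5$.

Consider the term with $\nabla\chi$. The vector $\nu_i$ is $\psi_i/\eta$ rotated by a right angle. Hence $\bar\nu\cdot\bar\psi=0$ and
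$$
\bar\nu\cdot\nabla\chi=\bar r\,\eta\sin(\nabla x/\eta)=\bar r\,\nabla x+O\bigl((\nabla x)^2/\eta\bigr).
$$
The error contributes $O(\delta X/\eta)$ to (5.10). Thus
$$
\mathcal E(\sigma)\ge2\beta\sum_ec_e\,\bar r\,\nabla h\,\nabla x-\beta^2\kappa-C\eta^2X.\tag{5.11}
$$

If $\omega>0$, then $2\beta\bar r\,\nabla h=\nabla\theta+O(\delta|\nabla h|)$ and $\beta^2=G(\omega)$. If $\omega<0$, then $\mathcal E(\theta,x)=0$ and $\beta^2=-G(\omega)$, and by (A.1) the first term on the right of (5.11) equals $\beta\,\mathcal E(h,x)=2\beta^2\kappa$. In either case,
$$
\mathcal E(\sigma)\ge\mathcal E(\theta,x)-\kappa G(\omega)-C\eta^2X .
$$
Together with (5.9), this proves the lemma. ∎

*Proof of Theorem 5.1.* Since $|\mathcal E(\theta,x)|\le C\sqrt{\kappa X}$ and $1-\vartheta=3\eta$, Lemmas 5.2 and 5.3 give, for small $\eta$,
$$
e^{-\alpha F}\mathcal Le^{\alpha F}\le\alpha\kappa G(\omega)+C\eta\sqrt{\kappa X}+C\eta^2X-c\eta X\le\alpha\kappa\bigl(G(\omega)+C\eta\bigr).
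$$
Hence $e^{t\mathcal L}e^{\alpha F}\le e^{\alpha\kappa t(G(\omega)+C\eta)}e^{\alpha F}$. The theorem follows from (5.6). ∎

## 6. Exponential tightness and the proof of the main result

*Proof of Theorem 2.1.* Let $-1/T_1<\lambda<1/T_0$, $a=\lambda T_0$ and $b=-\lambda T_1$. Then $\omega=\lambda(T_0-T_1)+\lambda^2T_0T_1$. Since $0\le Z_i\le1$, Lemma 3.1, condition 3 and Jensen's inequality show that
$$
\sup_n|V_n|^{-1}\bigl|\ln Ee^{\lambda Q_n(t_n)}-\ln EW_n(t_n)\bigr|<\infty .
$$
By conditions 1 and 2 and Theorem 3.1, (2.1) holds whenever $\omega\ne0$. This excludes at most two values of $\lambda$. The prelimit functions are convex and $\Lambda$ is continuous, so (2.1) holds at those values too.

Let $J_n=Q_n(t_n)/v_n$. Condition 2 gives $v_n\to\infty$. As (2.1) holds in a neighbourhood of $0$, the sequence $J_n$ is exponentially tight of order $v_n$. By Puhalskii's theorem [18], every subsequence of an exponentially tight sequence has a further subsequence that obeys the LDP with some deviation function $\tilde I$. It suffices to show that $\tilde I=I$.

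Varadhan's lemma [10, Theorem 4.3.1] applies to the function $J\mapsto\lambda J$, because (2.1) is also available at a slightly larger multiple of $\lambda$. It gives
$$
\sup_J\bigl(\lambda J-\tilde I(J)\bigr)=\Lambda(\lambda),\qquad-1/T_1<\lambda<1/T_0 .
$$
The same relation at nearby values of $\lambda$ shows that $\lambda J-\tilde I(J)\to-\infty$ as $|J|\to\infty$. The supremum is therefore attained. Any maximiser is a subgradient of the differentiable function $\Lambda$, so it equals $\Lambda'(\lambda)$. Thus
$$
\tilde I(\Lambda'(\lambda))=\lambda\Lambda'(\lambda)-\Lambda(\lambda).
$$
By Lemma B.2, the right-hand side is $I(\Lambda'(\lambda))$, and $\Lambda'$ takes every real value. Hence $\tilde I=I$. ∎

## Appendix A. Inequalities for electrical networks

If $u$ vanishes at the reservoirs, then summation by parts and the harmonicity of $h$ give, for all $g$,
$$
\mathcal E(g,u)=-\langle\Delta g,u\rangle,\qquad\mathcal E(h,g)=\kappa(g_{\partial_1}-g_{\partial_0}),\qquad\mathcal E(g)\ge\kappa(g_{\partial_1}-g_{\partial_0})^2.\tag{A.1}
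$$
Let $P_s=e^{s\Delta}$ act on $\ell^2(V)$, with zero values at the reservoirs. Its kernel $p_s$ is symmetric and substochastic. The next lemma is a standard estimate of Nash type.

**Lemma A.1.** *If a scalar or vector function $u$ vanishes at the reservoirs, then*
$$
\max_i|u_i|^2\le\sqrt8\,\|u\|\,\mathcal E(u)^{1/2}.\tag{A.2}
$$
*Furthermore, for all $l\in V$,*
$$
\int_0^\infty(P_s\Gamma)_l\,ds\le\frac14,\qquad\int_0^\infty\sum_{i\in V}\Gamma_i\,p_s(i,l)^2\,ds\le7\delta.\tag{A.3}
$$

*Proof.* Sum the identity $\nabla|u|^2=2\bar u\cdot\nabla u$ along a self-avoiding path from $i$ to a reservoir. The Cauchy–Schwarz inequality and $c_e\ge1/2$ give (A.2).

The function $h(1-h)$ vanishes at the reservoirs, and $-\Delta(h(1-h))=\Gamma$. The first integral in (A.3) thus equals $h_l(1-h_l)$.

By the spectral theorem, $\|P_sf\|\le\|f\|$ and $\mathcal E(P_sf)\le\|f\|^2/s$. Applying (A.2) to $P_sf$ gives $\sum_ip_s(i,l)^2\le\sqrt{8/s}$. The semigroup property then gives $p_s(i,l)\le4/\sqrt s$.

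Split the second integral in (A.3) at $s=\delta^{-2}$. The first part is at most $\delta^2\int_0^{\delta^{-2}}\sqrt{8/s}\,ds\le6\delta$. The second is at most $4\delta\int_0^\infty(P_s\Gamma)_l\,ds\le\delta$. ∎

## Appendix B. The variational problem of the additivity principle

Write $G=G(\omega)$. Let $S$ solve $S''=-GS$ with $S(0)=0$ and $S'(0)=1$. Then $S>0$ on $(0,1]$, and
$$
S'(1)=\sqrt{1-\omega},\qquad G\,S(1)^2=\omega,\qquad G'(\omega)=\frac1{S(1)\sqrt{1-\omega}} .
$$

**Lemma B.1.** *For $a,b<1$, there is a smooth $q>0$ on $[0,1]$ such that*
$$
q''=-Gq,\qquad\int_0^1q^{-2}=1,\qquad q(0)q'(0)=a,\qquad q(1)q'(1)=-b.\tag{B.1}
$$

*Proof.* Choose $q_0,q_1>0$ with $q_0q_1=S(1)$ and $q_0/q_1=\sqrt{(1-a)/(1-b)}$. Put
$$
q(s)=\frac{q_0S(1-s)+q_1S(s)}{S(1)} .
$$
The Wronskian $S'q-Sq'$ equals $q_0$, so $(S/q)'=q_0q^{-2}$. Hence $\int_0^1q^{-2}=S(1)/(q_0q_1)=1$. Finally,
$$
q(0)q'(0)=1-S'(1)\frac{q_0}{q_1}=a,\qquad q(1)q'(1)=S'(1)\frac{q_1}{q_0}-1=-b .
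$$
∎

**Lemma B.2.** *The derivative $\Lambda'$ maps $(-1/T_1,1/T_0)$ onto $\mathbb R$, and*
$$
I(\Lambda'(\lambda))=\lambda\Lambda'(\lambda)-\Lambda(\lambda).
$$

*Proof.* At the left and right ends of the interval, $\omega\to1$ and $d\omega/d\lambda\to\mp(T_0+T_1)$. The continuous function $\Lambda'$ therefore tends to $\mp\infty$, which proves the first claim.

For $\lambda=0$, the linear profile shows that $I(T_0-T_1)=0$, as required. Let $\lambda\ne0$. Take $q$ from the proof of Lemma B.1, with $a=\lambda T_0$ and $b=-\lambda T_1$, and put
$$
\rho=\frac{qq'}\lambda,\qquad J=\frac{q'^2+Gq^2}\lambda .
$$
Then $J$ is constant, $\rho(0)=T_0$ and $\rho(1)=T_1$. The function $q'$ solves the same differential equation as $q$, so
$$
q'(s)=\frac{q'(0)S(1-s)+q'(1)S(s)}{S(1)}
$$
has the sign of $\lambda$. Thus $\rho>0$. Evaluating $J$ at $0$, with $q_0^2=S(1)(1-a)/\sqrt{1-\omega}$, gives
$$
\lambda J=\frac{a^2}{q_0^2}+Gq_0^2=\frac{a+b-2ab}{S(1)\sqrt{1-\omega}}=\lambda\Lambda'(\lambda).
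$$

In terms of $l=\ln\rho$, the functional in (1.1) is
$$
\frac J2\Bigl(\frac1{T_0}-\frac1{T_1}\Bigr)+\frac14\int_0^1\bigl(J^2e^{-2l}+l'^2\bigr).
$$
It is convex in $l$, and its Euler equation is $l''=-J^2e^{-2l}$. The chosen profile solves this equation, because $\rho''=-4G\rho$ and $\rho'^2+4G\rho^2=J^2$. It is therefore a minimiser. Since $J+\rho'=2q'^2/\lambda$,
$$
I(J)=\int_0^1\frac{q'^2}{q^2}=\int_0^1\frac{\lambda J-Gq^2}{q^2}=\lambda J-\Lambda(\lambda).
$$
∎
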